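\documentclass[12pt]{amsart}

\usepackage{fullpage,amssymb,amsfonts,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Rb}{\overline{\R^n}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Uniformly quasiregular maps and wandering domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 3$ there are uniformly quasiregular maps $f:\R^n\to\R^n$ of degree three with wandering Fatou components and with infinitely many superattracting cycles.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

A quasiregular self-map of $\Rb=\R^n\cup\{\infty\}$ is uniformly quasiregular, or uqr, when a single bound on the distortion serves for all of its iterates. Since the work of Iwaniec and Martin \cite{IM}, these maps have been studied as the counterparts of rational maps in higher real dimensions; see \cite{Ber,HMM} and \cite[Chapter 21]{IMbook}.

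Two finiteness theorems govern the Fatou set of a rational map of degree at least two. By a theorem of Fatou and Julia, there are only finitely many attracting cycles \cite{Mil}. By Sullivan's theorem \cite{Sul}, there are no wandering domains: every component of the Fatou set is eventually periodic. Both statements hold for uqr maps when $n=2$, because such maps are quasiconformally conjugate to rational maps \cite{Hin}. As far as we know, both have been open for every $n\geq 3$. The closest results are these:
\begin{itemize}
\item the conformal trap maps of \cite{IM,Mar}, the maps of Fletcher and Wu \cite{FW} with wild Cantor Julia sets and the maps of Nicks \cite{NicCantor} have a single Fatou component, and Mayer's power maps \cite{May} have two;
\item uqr maps with infinitely many Fatou components were found only recently, by Martin and Peltonen \cite{MP26} and by Fletcher and Martin \cite{FM};
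\item Fletcher and Martin \cite{FM} proved both finiteness theorems for uqr maps which expand uniformly near the Julia set;
\item wandering domains occur for quasiregular maps which are not uqr \cite{BFN,Nic}.
\end{itemize}
We show that both finiteness theorems fail in every dimension above two.

\begin{theorem}\label{thm:main}
Let $n\geq 3$ and $d\geq 3$. There is a uniformly quasiregular map $f:\R^n\to\R^n$ of polynomial type and degree $d$ which has a wandering domain. Further, $f$ can be chosen so that it has infinitely many wandering domains with pairwise disjoint orbits and infinitely many superattracting cycles, and so that every bounded Fatou component is a round ball.
\end{theorem}

In fact the way in which Fatou components return to one another can be prescribed freely. Let $\sigma$ be a self-map of a countably infinite set $\Lambda$. We say that a uqr map $f$ \emph{realizes} $\sigma$ if it has an attracting fixed point $z_0$ and distinct Fatou components $D_j$, $j\in\Lambda$, outside the basin of $z_0$, such that:
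\begin{enumerate}[(R1)]
\item every Fatou component outside the basin of $z_0$ is a round ball, and some iterate of $f$ maps it onto one of the $D_j$;
\item the first of the sets $f(D_j),f^2(D_j),\ldots$ to belong to the family $\{D_i\}_{i\in\Lambda}$ is $D_{\sigma(j)}$;
\item when all the $D_j$ are identified with the unit ball by translating and scaling, each first return map $D_j\to D_{\sigma(j)}$ becomes the same uqr power map $P$ of degree two.
\end{enumerate}
A \emph{simple branch value} of a quasiregular map is a point over which there is exactly one branch point, the map being quasiconformally equivalent near that point to the winding map of degree two; see Section \ref{sec:qr}.

\begin{theorem}\label{thm:realize}
Let $n\geq 3$ and let $\sigma$ be any self-map of a countably infinite set.
\begin{enumerate}[(a)]
\item For each $d\geq 3$, the map $\sigma$ is realized, with $z_0=\infty$, by a uqr map of polynomial type and degree $d$. The dilatation of its iterates has a bound depending only on $n$ and $d$.
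\item If $h:\Rb\to\Rb$ is any quasiregular map of degree at least three with a simple branch value, then there are quasiconformal homeomorphisms $\varphi,\psi$ of $\Rb$ such that $\varphi\circ h\circ\psi$ is uqr and realizes $\sigma$.
\end{enumerate}
\end{theorem}

Part (b) carries wandering domains to other manifolds, for instance to all oriented spherical space forms.

\begin{corollary}\label{cor:manifold}
Let $M$ be a closed, connected, oriented Riemannian manifold of dimension $n\geq 3$ which admits a non-constant quasiregular map $\Rb\to M$. Then $M$ has a uqr self-map with a wandering domain.
\end{corollary}

The outer part of our construction follows Fletcher and Wu \cite{FW}: a branched cover joins finitely many expanding similarities to a power map near infinity. We glue with Sullivan's annulus theorem, as in \cite{Mar,MP10,NicCantor}. To this we add a branch point which is mapped to a repelling fixed point $p$, and a sequence of balls $W_j$, centered on the branch set, which converge to this branch point. The orbit of $W_j$ lingers near $p$ and then comes back, and we make the return map a copy of the power map, sending the center of $W_j$ to the center of $W_{\sigma(j)}$. The idea of paying for the expansion near a fixed point with the contraction at a sequence of critical points is familiar from Bishop's oscillating wandering domain for an entire function \cite{Bis}, and has a relative in the work of Colli and Vargas on surface diffeomorphisms \cite{CV}.

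The main difficulty is to bound the distortion of the iterates. In \cite{FW}, an orbit undergoes at most two non-conformal steps before the power map at infinity takes over. Here there is no such bound. A run of returns $W_j\to W_{\sigma(j)}\to W_{\sigma^2(j)}\to\cdots$ composes to an iterate of the power map and so has bounded distortion, but an orbit may break off one run and start another infinitely often. We deform the coordinates around each $D_j$, on infinitely many small balls, so that every run which is followed by another run is exactly a similarity. Only the last run then contributes any distortion.

The construction needs infinitely many branch points for a map of finite degree, and this is why it has no planar version. The outcome parallels the failure of the Ahlfors finiteness theorem for Kleinian groups acting on $\overline{\R^3}$, found by Kapovich and Potyagailo \cite{KP}. We do not know whether Theorem \ref{thm:main} holds with $d=2$, or whether a uqr map can have a wandering domain on which all the iterates are injective.

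Section \ref{sec:pre} collects background and describes power maps of every degree. In Section \ref{sec:straight} we make the Zorich map conformal on small balls. Section \ref{sec:basic-cover} builds the branched cover of degree two which produces the returns, and Section \ref{sec:f} assembles $f$ and proves the results above.

\section{Preliminaries}\label{sec:pre}

Throughout, $n\geq 3$ and $\N=\{1,2,\ldots\}$. The open ball with center $x$ and radius $r$ is $B(x,r)$, and if $\Delta=B(x,r)$ then $s\Delta=B(x,sr)$. Similarities, M\"obius maps and quasiconformal maps are understood to be sense-preserving. A homeomorphism is \emph{supported} in a set if it is the identity outside that set.

\subsection{Quasiregular maps}\label{sec:qr}

A continuous map $f\in W^{1,n}_{\rm loc}$ of a domain in $\R^n$ into $\R^n$ is $K$-quasiregular if $|f'(x)|^n\leq KJ_f(x)$ almost everywhere, and $K$-quasiconformal if it is also injective. The definition extends to $\Rb$ and to oriented Riemannian manifolds. A quasiregular self-map of $\R^n$ is of polynomial type if it tends to $\infty$ at $\infty$; it then extends to a quasiregular self-map of $\Rb$.

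We use the following standard facts from \cite{Ric,Vai}. A non-constant quasiregular map is open and discrete, and is differentiable with $J_f>0$ almost everywhere. Images and preimages of null sets are null. The branch points, at which the map is not locally injective, form a closed null set. For a self-map of $\Rb$, the local indices over any point add up to the degree. Compositions of quasiregular maps are quasiregular, locally uniform limits of $K$-quasiregular maps are $K$-quasiregular, and uniformly bounded families of $K$-quasiregular maps are normal. Spheres and proper affine subspaces are removable for quasiconformal homeomorphisms.

It is convenient to measure dilatation by
\[
H(x,f)=|f'(x)|\,|f'(x)^{-1}|.
\]
This quantity is submultiplicative under composition and is unchanged on passing to a local inverse. A $K$-quasiregular map has $H\leq K$ almost everywhere, and a quasiregular map with $H\leq H_0$ almost everywhere is $H_0^{n-1}$-quasiregular.

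Suppose that $K$-quasiconformal homeomorphisms $\psi_i$ of $\R^n$ are supported in pairwise disjoint open sets $U_i$ whose diameters tend to $0$. The map which equals $\psi_i$ on $U_i$ and the identity elsewhere is a bijection, and is the uniform limit of the $K$-quasiconformal maps $\psi_1\circ\cdots\circ\psi_i$. So it is $K$-quasiconformal. We say that it is obtained by \emph{gluing} the $\psi_i$.

Let $w:\R^n\to\R^n$ be the winding map which doubles the polar angle in the $(x_1,x_n)$-plane and leaves the radius and the other coordinates unchanged. It is quasiregular and $|w(x)|=|x|$. Its fibers are the sets $\{x,\iota(x)\}$, where
\[
\iota(x)=(-x_1,x_2,\ldots,x_{n-1},-x_n).
\]
The branch set of $w$ is the \emph{axis} $\{x_1=x_n=0\}$, which contains the unit vector $e_2$ because $n\geq 3$. For $c$ on the axis and $s>0$,
\begin{equation}\label{eq:w}
w(c+sx)=c+s\,w(x).
\end{equation}
A branch point $x$ of a quasiregular map $h$ is \emph{simple} if $h\circ a=b\circ w$ for some quasiconformal embeddings $a,b$ of $B(0,1)$ with $a(0)=x$. A point $y$ is a \emph{simple branch value} if $h^{-1}(y)$ contains exactly one branch point and this point is simple.

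\begin{lemma}\label{lem:factor}
Let $g$ be quasiregular on $\R^n$ or on a ball centered at $0$, and suppose that its fibers are the sets $\{x,\iota(x)\}$. Then $g=\alpha\circ w$ with $\alpha$ quasiconformal.
\end{lemma}

\begin{proof}
The equation defines an injective map $\alpha$, which is continuous since $w$ is open. Off the axis, $\alpha$ is locally $g\circ w^{-1}$ and has bounded dilatation. The axis is removable.
\end{proof}

\subsection{Uqr mappings}

Let $f$ be uqr and not injective. The Fatou set $F(f)$ is the largest open set on which the iterates $f^k$ form a normal family, and the Julia set $J(f)$ is its complement. Both sets are completely invariant, and $f$ maps each component of $F(f)$ onto a component of $F(f)$. A component $U$ is a \emph{wandering domain} if the components $f^k(U)$, $k\geq 0$, are all distinct. A fixed point is \emph{attracting} if the iterates converge to it uniformly on a neighborhood, and \emph{superattracting} if it is also a branch point. These terms apply to a cycle of period $k$ by passing to $f^k$.

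\subsection{Uqr power mappings}\label{sec:power}

Mayer's power maps \cite{May} are built from a Zorich map over a cube, and their degrees are $(n-1)$-th powers. Replacing the cube by a suitable box gives every degree.

Fix $d\geq 2$, and put $m=n-1$ and $\lambda=d^{1/m}$. Write points of $\R^n$ as $u=(u_1,\ldots,u_m,t)$, call $t$ the height, and set $\xi_i=\lambda^iu_i$. For $\xi\in[0,1]^m$, let $\zeta(\xi)$ be the radial projection to the unit sphere of the point
\[
\Big(2\xi_1-1,\ \ldots,\ 2\xi_m-1,\ 1-\max_i|2\xi_i-1|\Big).
\]
This is a bi-Lipschitz map of the cube onto the closed upper hemisphere. Extend $\zeta$ to $\R^m$ so that the reflection in each hyperplane $\xi_i=l$, $l\in\Z$, corresponds to the reflection in $\{x_n=0\}$. The Zorich map
\[
Z:\R^n\to\R^n\setminus\{0\},\qquad Z(u)=e^t\zeta(\xi),
\]
is quasiregular and onto. Its fibers are the orbits of the group $\Gamma$ of isometries of $\R^n$ which are products of an even number of reflections in these hyperplanes.

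Consider the similarity
\[
A(u)=\lambda\,(u_2,\ldots,u_m,\pm u_1,t),
\]
with the sign chosen so that $\det A>0$. It acts on $\xi$ by $\xi\mapsto(\xi_2,\ldots,\xi_m,\pm d\,\xi_1)$. Hence $A\Gamma A^{-1}$ is a subgroup of $\Gamma$ of index $d$, and
\begin{equation}\label{eq:schroder}
P_d\circ Z=Z\circ A,\qquad P_d(0)=0,
\end{equation}
defines a map $P_d:\R^n\to\R^n$ of degree $d$. Since $P_d^k\circ Z=Z\circ A^k$ and $A^k$ is a similarity, $P_d$ is uqr; see \cite{May} and \cite[Section 21.4]{IMbook}. For $s>0$,
\begin{equation}\label{eq:homog}
|P_d(x)|=|x|^\lambda,\qquad P_d(sx)=s^\lambda P_d(x).
\end{equation}

\begin{lemma}\label{lem:power}
\begin{enumerate}[(i)]
\item $P_2=\alpha\circ w$ for a quasiconformal homeomorphism $\alpha$ of $\R^n$.
\item For each $d\geq 2$ there is a quasiregular map $h_d:\R^n\to\R^n$ of degree $d$ which equals $P_d$ outside a compact set and has a simple branch value in $\R^n$.
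\end{enumerate}
\end{lemma}

\begin{proof}
(i) When $d=2$ we have $A^{-1}\Gamma A=\Gamma\cup\Gamma\gamma$, where $\gamma$ is the translation $\xi_1\mapsto\xi_1+1$. So the fibers of $P_2$ other than $\{0\}$ are the sets $\{Z(u),Z(\gamma u)\}$. Now $\gamma$ is the product of the reflections $\xi_1\mapsto-\xi_1$ and $\xi_1\mapsto 1-\xi_1$, which $Z$ carries to the reflections $x_n\mapsto -x_n$ and $x_1\mapsto-x_1$. Thus $Z\circ\gamma=\iota\circ Z$, and Lemma \ref{lem:factor} applies.

(ii) Take $u$ with $\xi_1=1/d$, $\xi_2=0$ and $\xi_i=1/2$ for $i>2$. Exactly one $\xi$-coordinate of $u$ is an integer, so $Z$ is injective near $u$. Exactly two $\xi$-coordinates of $Au$ are integers, so near $Au$ the fibers of $Z$ are the orbits of a half-turn about an $(n-2)$-plane through $Au$. By Lemma \ref{lem:factor} and \eqref{eq:schroder}, $x=Z(u)$ is a simple branch point of $P_d$.

Let $V$ be a ball about $y=P_d(x)$ so small that the component $U$ of $P_d^{-1}(V)$ containing $x$ contains no other preimage of $y$. Choose a diffeomorphism $\tau$, supported in a compact subset of $V$, such that no branch point of $P_d$ lies over $\tau^{-1}(y)$. Put $h_d=P_d$ on $U$ and $h_d=\tau\circ P_d$ elsewhere. Then $y$ is a simple branch value of $h_d$.
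\end{proof}

\subsection{Extending quasiconformal embeddings of balls}

We use the quasiconformal annulus theorem in the following form. A more general statement is recorded in \cite[Section 2]{NicCantor}.

\begin{theorem}[Sullivan \cite{SulAnn}; see Tukia and V\"ais\"al\"a \cite{TV}]\label{thm:annulus}
Let $\Delta$ and $\Delta'$ be round balls with $\overline\Delta\subset\Delta'$, and let $g$ be a quasiconformal embedding of a neighborhood of $\overline\Delta$ with $g(\overline\Delta)\subset\Delta'$. Then some quasiconformal homeomorphism of $\R^n$ supported in $\Delta'$ agrees with $g$ on $\overline\Delta$.
\end{theorem}

\begin{corollary}\label{cor:extend}
Let $\Delta_1,\ldots,\Delta_l$ be round balls with disjoint closures, and let $g$ be a quasiconformal embedding into $\R^n$ of a neighborhood $U$ of $\bigcup_i\overline{\Delta_i}$. Then some compactly supported quasiconformal homeomorphism of $\R^n$ agrees with $g$ on $\bigcup_i\overline{\Delta_i}$.
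\end{corollary}

\begin{proof}
After composing $g$ with a compactly supported diffeomorphism, we may assume that $g$ fixes the center of each $\Delta_i$. For small $s$ we then have $g(\overline{s\Delta_i})\subset\Delta_i$, and Theorem \ref{thm:annulus} gives a compactly supported extension $g_1$ of the restriction of $g$ to $\bigcup_i\overline{s\Delta_i}$. Let $\kappa$ be a quasiconformal homeomorphism, supported in a compact subset of $U$, which shrinks each $\Delta_i$ radially onto $s\Delta_i$. Extend $\kappa'=g\circ\kappa\circ g^{-1}$ by the identity outside $g(U)$. Then $(\kappa')^{-1}\circ g_1\circ\kappa$ is the required map.
\end{proof}

\section{Straightening the Zorich map}\label{sec:straight}

From now on $Z$, $\Gamma$, $A$ and $\lambda=2^{1/m}$ are the objects of Section \ref{sec:power} for degree two.

\subsection{Straightening a smooth map}

The first lemma is a standard interpolation. We include the proof because the uniformity of the constants matters.

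\begin{lemma}\label{lem:smooth}
For each $M\geq 1$ there are $\theta\in(0,1/2)$ and $K\geq 1$, depending only on $M$ and $n$, with the following property. Let $g:B(0,1)\to\R^n$ be a sense-preserving $C^2$ embedding with $g(0)=0$ and with $|g'|$, $|(g')^{-1}|$ and $|g''|$ at most $M$. Then there is a $K$-quasiconformal homeomorphism $\Theta$ of $\R^n$, supported in $g(B(0,1/2))$, such that $\Theta\circ g$ is the identity on $B(0,\theta)$.
\end{lemma}

\begin{proof}
By the polar decomposition there is a smooth path $T(s)$, $s\in\R$, of invertible matrices with $T(s)=I$ for $s\leq 0$ and $T(s)=g'(0)$ for $s\geq 1$, for which $|T|$, $|T^{-1}|$ and $|dT/ds|$ are at most $M_1=M_1(M,n)$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. For $0<a<1/4$, put $\widetilde g(0)=0$ and
\[
\widetilde g(x)=T(s(x))\,x+\chi(|x|/a)\,\big(g(x)-g'(0)x\big),\qquad s(x)=2-\frac{\log|x|}{\log a}.
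\]
Then $\widetilde g(x)=x$ for $|x|\leq a^2$ and $\widetilde g(x)=g(x)$ for $|x|\geq 2a$. For $0<|x|\leq 2a$,
\[
|\widetilde g'(x)-T(s(x))|\leq\frac{M_1}{\log(1/a)}+CMa,
\]
where $C$ depends only on $\chi$. Fix $a=a(M,n)$ so that the right side is below $1/(2M_1)$. Then $\widetilde g$ is a sense-preserving local diffeomorphism whose dilatation is bounded in terms of $M$ and $n$. It agrees with the embedding $g$ outside $B(0,2a)$, so by degree theory it is a diffeomorphism onto $g(B(0,1))$. Take $\theta=a^2$, and extend $\Theta=\widetilde g\circ g^{-1}$ by the identity.
\end{proof}

\subsection{A line along which all preimages can be straightened}

\begin{lemma}\label{lem:line}
There are a unit vector $v$ and constants $\eta,\theta\in(0,1/2)$ and $K\geq 1$, depending only on $n$, such that the set $\Sigma=Z^{-1}(\R v)$ has the following properties.
\begin{enumerate}[(i)]
\item $\Sigma$ is a union of vertical lines, any two of which are at least $2\eta$ apart.
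\item Let $k\geq 0$, $A^ku\in\Sigma$ and $N=B(u,\eta\lambda^{-k})$. Then there is a $K$-quasiconformal homeomorphism $\Theta$ of $\R^n$, supported in $Z(N)$, such that
\[
\Theta(Z(u'))=Z(u)+|Z(u)|\,(u'-u)\qquad\text{for }u'\in\theta N.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cH\subset\R^n$ be the union of the vertical hyperplanes given by $2\xi_i\in\Z$ and by $\xi_i\pm\xi_l\in\Z$, $i\neq l$. On each component of $\R^n\setminus\cH$ the map $Z$ is injective and has the form $e^t\ell(\xi)/|\ell(\xi)|$, where $\ell$ is an affine bijection of $\R^m$ onto a hyperplane which misses the origin. These components are bounded in $\xi$, and there are finitely many of them up to translation of $\xi$ by $2\Z^m$, under which $Z$ is invariant. So for some $M=M(n)$,
\begin{equation}\label{eq:bounds}
e^{-t}|Z'|\leq M,\qquad e^{t}|(Z')^{-1}|\leq M,\qquad e^{-t}|Z''|\leq M\qquad\text{on }\R^n\setminus\cH.
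\end{equation}

The map $A^m$ acts on $\xi$ as multiplication by $\pm2$, so $A^m\cH\subset\cH$. Therefore
\[
\cH^*=\cH\cup A\cH\cup\cdots\cup A^{m-1}\cH
\]
contains $A^k\cH$ for every $k\geq 0$. It is a locally finite union of vertical hyperplanes, invariant under translation of $\xi$ by $2\Z^m$. The cone $Z(\cH^*)$ is a null set, so we can choose a unit vector $v$ with $\pm v\notin Z(\cH^*)$. Then $\Sigma$ misses $\cH^*$ and consists of finitely many vertical lines up to translation of $\xi$ by $2\Z^m$. Choose $\eta<1/2$ so that (i) holds and $\Sigma$ is at distance at least $\eta$ from $\cH^*$.

For $N$ as in (ii), the ball $A^kN=B(A^ku,\eta)$ misses $\cH^*$, and so $N$ misses $\cH$. Put $r=\eta\lambda^{-k}$. By \eqref{eq:bounds}, the map
\[
g(x)=\frac{Z(u+rx)-Z(u)}{r\,|Z(u)|}
\]
satisfies the hypotheses of Lemma \ref{lem:smooth} with the constant $2M$. Scaling back gives (ii).
\end{proof}

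Choose a rotation $O$ with $Ov=e_2$. \emph{We replace $Z$ by $O\circ Z$ and put $P=O\circ P_2\circ O^{-1}$.} Then \eqref{eq:schroder} and \eqref{eq:homog} hold for $P$, and Lemma \ref{lem:line} holds with $v=e_2$. By Lemma \ref{lem:power}, $P=(O\circ\alpha)\circ w\circ O^{-1}$. Apply Corollary \ref{cor:extend} to $O\circ\alpha$ and to $O^{-1}$ on the closed unit ball. This gives $R_0\geq 2$ and quasiconformal homeomorphisms $\varphi_0,\psi_0$ of $\R^n$, supported in $B(0,R_0)$, such that
\begin{equation}\label{eq:graft}
P=\varphi_0\circ w\circ\psi_0\ \text{ on }B(0,1),\qquad\psi_0(B(0,1))=B(0,1).
\end{equation}

\section{A basic covering map}\label{sec:basic-cover}

Fix $d\geq 3$ and $\sigma:\Lambda\to\Lambda$. In this section we construct a quasiregular branched cover $G$ of degree two between two balls, which contains infinitely many copies of $P$.

\subsection{A self-similar chain of balls}\label{sec:chain}

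With $\eta,\theta,R_0$ from Section \ref{sec:straight}, put
\[
\delta=\min\Big\{\frac{\theta\eta}{4},\ \frac1{10R_0}\Big\},
\qquad c_j=\delta^je_2,\qquad r_j=\delta^{j+1},\qquad W_j=B(c_j,r_j)\quad(j\geq 0).
\]
Let $p=-2\delta^{-1}e_2$ and
\[
B=B(p,4/\delta),\qquad B_0=B(0,2\delta),\qquad B_1=B(p,4).
\]
Put $q=d-2$. If $q\geq 2$, choose also balls $B_2,\ldots,B_q$ whose closures are disjoint and lie in $W_0$. Since $\delta\leq 1/20$ and $R_0\delta\leq 1/10$:
\begin{itemize}
\item the balls $B_0,\ldots,B_q$ have disjoint closures, contained in $B$;
\item the balls $R_0W_j$, $j\geq 1$, are disjoint, miss the origin and lie in a compact subset of $B_0$;
\item for $j\geq 1$, the ball $B(c_j,2)$ contains $B_0\cup W_0$ and lies in $B\setminus B_1$.
\end{itemize}
Fix similarities $S_i$ with $S_i(B_i)=B$ for $0\leq i\leq q$, where
\[
S_0(x)=p+2\delta^{-2}x,\qquad S_1(x)=L(x)=p+\delta^{-1}(x-p).
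\]
These choices give
\begin{equation}\label{eq:zoom}
L^{j-1}(S_0(x))=p+2\delta^{-j-1}x=2\,\frac{x-c_j}{r_j}\qquad(j\geq 1).
\end{equation}

\subsection{The balls $D_j$}

We first identify $\Lambda$ with $\N$ in such a way that
\begin{equation}\label{eq:growth}
\sigma^k(j)=O(k)\quad\text{as }k\to\infty,\text{ for each }j.
\end{equation}
To do so, choose one forward orbit in each grand orbit of $\sigma$ which contains no periodic point. Give the $k$-th point of the $i$-th chosen orbit the label $2^i(2k+1)$, where $i\geq 1$ and $k\geq 0$, and give the remaining points distinct odd labels. Then renumber the labels in increasing order so that they fill $\N$; no label increases. Every forward orbit is finite or merges with a chosen one, so \eqref{eq:growth} holds.

For $j\geq 1$ and $k\geq 0$, define
\[
t_{j,k}=\sum_{i=k}^\infty\lambda^{-i}\log\frac{2}{r_{\sigma^i(j)}},\qquad\rho_j=2e^{-t_{j,0}}.
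\]
The series converges by \eqref{eq:growth}. The numbers $t_{j,k}$ decrease strictly to $0$ as $k\to\infty$, and
\begin{equation}\label{eq:t}
\lambda\,t_{j,k+1}=t_{\sigma(j),k}.
\end{equation}
Set
\[
V_{j,k}=B(c_j,\rho_je^{t_{j,k}}),\qquad D_j=B(c_j,\rho_j),\qquad T_j(x)=c_j+\rho_jx.
\]
Since $t_{j,0}-t_{j,1}=\log(2/r_j)$, we have
\[
V_{j,0}=B(c_j,2),\qquad V_{j,1}=W_j,\qquad\bigcap_kV_{j,k}=\overline{D_j}.
\]
By \eqref{eq:homog} and \eqref{eq:t}, the map $T_{\sigma(j)}\circ P\circ T_j^{-1}$ sends $V_{j,k+1}$ onto $V_{\sigma(j),k}$ and $D_j$ onto $D_{\sigma(j)}$.

\subsection{The return maps}

We now deform the coordinates $T_j$. Property (ii) below is what will make $f$ uniformly quasiregular.

\begin{lemma}\label{lem:charts}
There are quasiconformal homeomorphisms $\Phi_j$ of $\R^n$, $j\geq 1$, with dilatation bounded in terms of $n$, which have the following properties.
\begin{enumerate}[(i)]
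\item $\Phi_j=T_j$ outside the shells $\{e^{t_{j,k+1}}<|x|<e^{t_{j,k}}\}$, $k\geq 0$, and $T_j^{-1}\circ\Phi_j$ maps each of these shells onto itself.
\item For $j,k\geq 1$, put
\[
R_{j,k}=\Phi_{\sigma^k(j)}\circ P^k\circ\Phi_j^{-1}:V_{j,k}\to V_{\sigma^k(j),0}.
\]
If $x\in V_{j,k}$ and $R_{j,k}(x)\in W_i$, where $i\geq 0$ and $i\neq\sigma^k(j)$, then there is a ball in $V_{j,k}$ which contains $x$ and which $R_{j,k}$ maps onto $2W_i$ by a similarity.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_j=\{0,c_0,c_1,\ldots,c_{j-1}\}$. For $y\in Y_j$, put
\[
C_j(y)=B(y,\theta\eta\,|y-c_j|).
\]
Each ball $2W_i$ with $i\neq j$ lies in one of the $C_j(y)$. Indeed, if $i<j$ then $2r_i\leq\theta\eta\delta^i/2\leq\theta\eta|c_i-c_j|$, so $2W_i\subset C_j(c_i)$. If $i>j$ then $2W_i\subset B(0,2\delta^{j+1})\subset C_j(0)$.

The set $X_j=(T_j\circ Z)^{-1}(Y_j)$ lies in $\Sigma$, because $Y_j$ and $c_j$ lie on the line $\R e_2$. For $y\in Y_j$ we have $\delta^j\leq|y-c_j|\leq 1$, so the points of $X_j$ have heights in
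\[
[\,t_{j,1}+\log(1/\delta),\ t_{j,0}-\log 2\,].
\]
Two distinct points of $X_j$ on the same vertical line lie over points $c_i,c_l$ with $i<l<j$, and their heights differ by
\[
\log\frac{\delta^i-\delta^j}{\delta^l-\delta^j}\geq\log\frac1\delta>1.
\]
Together with Lemma \ref{lem:line}(i) and $\eta<1/2$, this shows that the balls $B(u,\eta)$, $u\in X_j$, are pairwise disjoint and lie in the slab $\{t_{j,1}<t<t_{j,0}\}$.

For $k\geq 0$, call the balls
\[
B(u,\eta\lambda^{-k}),\qquad A^ku\in X_{\sigma^k(j)},
\]
the \emph{$j$-balls of level $k$}. They are the images under $A^{-k}$ of the $\sigma^k(j)$-balls of level $0$, so by \eqref{eq:t} they lie in the slab $\{t_{j,k+1}<t<t_{j,k}\}$. Hence the $j$-balls of all levels are pairwise disjoint. The centers of those of level $k$ form the preimage under $Z$ of the finite set $(T_{\sigma^k(j)}\circ P^k)^{-1}(Y_{\sigma^k(j)})$. So $\Gamma$ permutes the $j$-balls of each level, with finitely many orbits.

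Choose one $j$-ball $N$ from each $\Gamma$-orbit. The sets $Z(N)$ are pairwise disjoint, because the fibers of $Z$ are the $\Gamma$-orbits, and their diameters tend to $0$. Glue the homeomorphisms which Lemma \ref{lem:line}(ii) provides for these balls to obtain a $K$-quasiconformal homeomorphism $\Theta_j$. Put
\[
\Phi_j=T_j\circ\Theta_j,\qquad Z_j=\Phi_j\circ Z.
\]
Each $Z(N)$ lies in one of the shells, so (i) holds.

The fibers of $Z_j$ are again the $\Gamma$-orbits, and $\Gamma$ consists of sense-preserving isometries. Thus $Z_j$ is a similarity on $\theta N$ for \emph{every} $j$-ball $N$. If $N$ has level $0$ and its center lies over $y\in Y_j$, then $Z_j(\theta N)=C_j(y)$. Consequently $Z_j^{-1}(C_j(y))$ is the union of these balls $\theta N$.

Now let $x$ and $i$ be as in (ii), and put $l=\sigma^k(j)$. By \eqref{eq:schroder},
\begin{equation}\label{eq:run}
R_{j,k}\circ Z_j=Z_l\circ A^k\qquad\text{on }\{t<t_{j,k}\}.
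\end{equation}
Since $R_{j,k}(c_j)=c_l\notin W_i$, we have $x\neq c_j$, and we can write $x=Z_j(u')$. Choose $y\in Y_l$ with $2W_i\subset C_l(y)$. Then $Z_l(A^ku')\in C_l(y)$, so $A^ku'\in\theta N'$ for an $l$-ball $N'$ of level $0$ with $Z_l(\theta N')=C_l(y)$. The ball $N=A^{-k}N'$ is a $j$-ball of level $k$, and $u'\in\theta N$. So $Z_j(\theta N)$ is a ball in $V_{j,k}$ containing $x$. By \eqref{eq:run}, on this ball
\[
R_{j,k}=(Z_l|_{\theta N'})\circ A^k\circ(Z_j|_{\theta N})^{-1}.
\]
This is a similarity onto $C_l(y)\supset 2W_i$, which proves (ii).
\end{proof}

Since $P$ is uqr, the dilatation of the maps $R_{j,k}$ is bounded in terms of $n$. By (i), \eqref{eq:homog} and \eqref{eq:t},
\begin{equation}\label{eq:nest}
R_{j,k}^{-1}(W_{\sigma^k(j)})=V_{j,k+1},\qquad R_{j,k+1}=R_{\sigma^k(j),1}\circ R_{j,k}\ \text{ on }V_{j,k+1},
\end{equation}
and
\begin{equation}\label{eq:D}
R_{j,1}=T_{\sigma(j)}\circ P\circ T_j^{-1}\qquad\text{on }\overline{D_j}.
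\end{equation}

\subsection{Placing all the return maps in one map of degree two}

\begin{lemma}\label{lem:G}
There are quasiconformal homeomorphisms $\varphi_*,\psi_*$ of $\R^n$, supported in a compact subset of $B_0$ and with dilatation bounded in terms of $n$, such that the map
\[
G=S_0\circ\varphi_*\circ w\circ\psi_*:B_0\to B
\]
satisfies $G^{-1}(p)=\{0\}$ and, for every $j\geq 1$,
\[
L^{j-1}\circ G=R_{j,1}\ \text{ on }W_j,\qquad G^{-1}(G(W_j))=W_j.
\]
\end{lemma}

\begin{proof}
Fix $j\geq 1$, and put $l=\sigma(j)$ and $Q_j(x)=c_j+r_jx$. By \eqref{eq:t}, $(r_j/\rho_j)^\lambda=e^{\lambda t_{j,1}}=2/\rho_l$. So \eqref{eq:homog} gives
\begin{equation}\label{eq:scale}
T_l\circ P\circ T_j^{-1}\circ Q_j=c_l+2P.
\end{equation}
By Lemma \ref{lem:charts}(i), each map $\Psi_i=\Phi_i\circ T_i^{-1}$ is supported in $B(c_i,2)$, preserves $W_i$ and is the identity on $\partial W_i$. Let
\[
\tau_j(x)=x+\tfrac12\min\{1,\max\{2-|x|,0\}\}\,c_l.
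\]
This is a $2$-bi-Lipschitz homeomorphism supported in $B(0,2)$, and on $B(0,1)$ it is the translation by $c_l/2$. Define
\[
a_j(x)=\tfrac12\Psi_l(2\tau_j(x)),\qquad
b_j=\begin{cases}Q_j^{-1}\circ\Psi_j^{-1}\circ Q_j&\text{on }B(0,1),\\ \text{identity}&\text{elsewhere}.\end{cases}
\]
Both maps are quasiconformal homeomorphisms supported in $B(0,2)$, with dilatation bounded in terms of $n$, and $b_j$ preserves $B(0,1)$. By \eqref{eq:scale} and \eqref{eq:graft},
\begin{equation}\label{eq:local}
R_{j,1}\circ Q_j=2\,a_j\circ P\circ b_j=2\,a_j\circ\varphi_0\circ w\circ\psi_0\circ b_j\qquad\text{on }B(0,1).
\end{equation}

The maps $Q_j\circ a_j\circ\varphi_0\circ Q_j^{-1}$, $j\geq 1$, are supported in the disjoint balls $R_0W_j$. Glue them to obtain $\varphi_*$. In the same way, glue the maps $Q_j\circ\psi_0\circ b_j\circ Q_j^{-1}$ to obtain $\psi_*$. The point $c_j$ lies on the axis, so $w$ commutes with $Q_j$ by \eqref{eq:w}. By \eqref{eq:zoom}, $L^{j-1}\circ S_0=2Q_j^{-1}$. Hence on $B(0,1)$ the map $L^{j-1}\circ G\circ Q_j$ equals the right side of \eqref{eq:local}, that is, $L^{j-1}\circ G=R_{j,1}$ on $W_j$.

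Finally, $\varphi_*$ and $\psi_*$ fix $0$, which gives $G^{-1}(p)=\{0\}$. Also $\psi_*(W_j)=W_j$ and $w(W_j)=w^{-1}(W_j)=W_j$, which gives $G^{-1}(G(W_j))=W_j$.
\end{proof}

\section{Proofs of the theorems}\label{sec:f}

\subsection{Construction of $f$}

Let $E=\Rb\setminus B$. We first build a map which does not depend on $\sigma$.

\begin{lemma}\label{lem:ambient}
Let $h:\Rb\to\Rb$ be quasiregular of degree $d$ with a simple branch value. There are quasiconformal homeomorphisms $\varphi,\psi$ of $\Rb$ such that $g=\varphi\circ h\circ\psi$ has the following properties.
\begin{enumerate}[(i)]
\item $g=S_0\circ w$ on $\overline{B_0}$, and $g=S_i$ on $\overline{B_i}$ for $1\leq i\leq q$.
\item $g$ maps the complement of $B_0\cup\cdots\cup B_q$ into $E$, and maps $E$ into $\inte E$.
\item On $E$, the iterates of $g$ have uniformly bounded dilatation and converge uniformly to a fixed point $z_0\in\inte E$.
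\end{enumerate}
For a suitable $h$, the map $g$ can be taken to be of polynomial type, with $z_0=\infty$.
\end{lemma}

\begin{proof}
After composing $h$ with M\"obius maps if necessary, the simple branch value $y$ and its preimages lie in $\R^n$. One preimage is a simple branch point, and the other $d-2=q$ are not branch points. By \eqref{eq:w} we may rescale the embeddings $a,b$ in the relation $h\circ a=b\circ w$ so that they are defined on $2B_0$ and have images as small as we please. Then $h$ has quasiconformal inverse branches $\beta_1,\ldots,\beta_q$ on $b(2B_0)$, whose images are disjoint from each other and from $a(2B_0)$, and all these sets lie in $\R^n$.

By Corollary \ref{cor:extend}, there are compactly supported quasiconformal homeomorphisms $\varphi$ and $\psi_1$ of $\R^n$ with
\[
\varphi^{-1}=b\circ S_0^{-1}\ \text{on }\overline B,\qquad
\psi_1=a\ \text{on }\overline{B_0},\qquad
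\psi_1=\beta_i\circ b\circ S_0^{-1}\circ S_i\ \text{on }\overline{B_i}\quad(i\geq 1).
\]
Then $g_1=\varphi\circ h\circ\psi_1$ satisfies (i). The sets $a(\overline{B_0})$ and $\beta_i(b(\overline{B_0}))$ account for all $d$ preimages under $h$, counted with local index, of each point of $b(\overline{B_0})$. So $g_1^{-1}(\overline B)=\bigcup_i\overline{B_i}$, and (ii) follows. Properties (i) and (ii) persist for $g=g_1\circ\psi_2$ whenever $\psi_2$ is a quasiconformal homeomorphism of $\Rb$ which is the identity on $\bigcup_i\overline{B_i}$. It remains to choose $\psi_2$ so that (iii) holds.

For general $h$ we use a conformal trap \cite{IM,Mar}. Take a small closed round ball $E'\subset\inte E$ near which $g_1$ has a quasiconformal inverse branch $\beta$, and a M\"obius map $\mu$ with $\mu(E)=E'$. The set $\beta(E')$ misses $\bigcup_i\overline{B_i}$. We want $\psi_2=\beta\circ\mu$ on $E$, and $\psi_2$ equal to the identity on $\bigcup_i\overline{B_i}$. Such a map exists by Corollary \ref{cor:extend}, applied in a M\"obius coordinate whose point at infinity lies outside $E\cup\beta(E')\cup\bigcup_i\overline{B_i}$. Then $g=\mu$ on $E$. A M\"obius map which sends a closed ball into its interior attracts the ball uniformly to a fixed point, so (iii) holds.

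For the last assertion, take $h(x)=p+h_d(x-p)$ with $h_d$ from Lemma \ref{lem:power}. No M\"obius maps are needed at the start, so $g_1(x)=p+P_d(x-p)$ for large $|x|$. Let $\psi_2$ be a radial bi-Lipschitz map about $p$ which is the identity on a ball $sB\supset\bigcup_i\overline{B_i}$, $s<1$, and equals $x\mapsto p+M(x-p)$ on $E$. If $M>1$ is large, then by \eqref{eq:homog}
\[
g(x)=p+M^{\nu}P_d(x-p)\quad\text{on }E,\qquad\nu=d^{1/(n-1)}.
\]
In the coordinate $z=M^{\nu/(\nu-1)}(x-p)$ this is the map $P_d$, and $E$ becomes $\{|z|\geq r\}$ for some $r>1$. So (iii) holds with $z_0=\infty$.
\end{proof}

With $g$ from Lemma \ref{lem:ambient} and $G$ from Lemma \ref{lem:G}, define
\[
f=\begin{cases}G&\text{on }B_0,\\ g&\text{on }\Rb\setminus B_0.\end{cases}
\]
The two maps agree near $\partial B_0$ in $B_0$, so $f$ is quasiregular. Let $\varphi'=S_0\circ\varphi_*\circ S_0^{-1}$, which is supported in $B$. Let $\psi'$ equal $\psi_*$ on $B_0$, equal $S_i^{-1}\circ(\varphi')^{-1}\circ S_i$ on $B_i$ for $i\geq 1$, and equal the identity elsewhere. Then $f=\varphi'\circ g\circ\psi'$. So $f$ has degree $d$, has the form required in Theorem \ref{thm:realize}(b), and is of polynomial type when $g$ is. Properties (ii) and (iii) of Lemma \ref{lem:ambient} hold for $f$.

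\subsection{Proof of Theorem \ref{thm:realize}}

We follow the orbits which start in $B_0$, then bound the dilatation, and finally identify the Fatou set.

\begin{lemma}\label{lem:orbits}
\begin{enumerate}[(i)]
\item For $j\geq 1$ we have $f^j=R_{j,1}$ on $W_j$, and $f^i(W_j)\subset B_1$ for $0<i<j$.
\item For $j,k\geq 1$, the map $R_{j,k}$ is the restriction to $V_{j,k}$ of an iterate $f^s$. Each of $f,f^2,\ldots,f^s$ has the form $L^{-i}\circ R_{j,l}$ on $V_{j,k}$, with $i\geq 0$ and $1\leq l\leq k$.
\item If $x\in B_0\setminus\{0\}$ lies in no $W_j$, then there is $k\geq 0$ such that $f^i(x)\in B_1$ for $1\leq i\leq k$ and $f^{k+1}(x)\notin B_0\cup\cdots\cup B_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:G}, $f=L^{-(j-1)}\circ R_{j,1}$ on $W_j$, and $R_{j,1}$ takes values in $B$. Since $L^{-i}(B)\subset B_1$ for $i\geq 1$ and $f=L$ on $B_1$, we obtain (i). Part (ii) follows from this and \eqref{eq:nest} by induction on $k$.

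In (iii) we have $G(x)\neq p$, so there is a least $k\geq 0$ with $L^k(G(x))\notin B_1$. Then $f^i(x)\in B_1$ for $1\leq i\leq k$, and $f^{k+1}(x)=L^k(G(x))$. Since $x\notin W_{k+1}$, Lemma \ref{lem:G} shows that $f^{k+1}(x)$ lies outside
\[
L^k(G(W_{k+1}))=B(c_{\sigma(k+1)},2).
\]
This ball contains $B_0$ and $B_2,\ldots,B_q$.
\end{proof}

Call a point $x$ \emph{good}, with \emph{successor} $x'$, in either of the following cases:
\begin{enumerate}[(G1)]
\item $x\in B_i$ for some $i\geq 1$, and $x'=f(x)$;
\item $x\in V_{j,k}\setminus V_{j,k+1}$ for some $j,k\geq 1$, and $x'=R_{j,k}(x)$ lies in some $W_i$, $i\geq 0$.
\end{enumerate}
In case (G2) we have $i\neq\sigma^k(j)$ by \eqref{eq:nest}, so Lemma \ref{lem:charts}(ii) applies. Thus in both cases \emph{the iterate of $f$ which takes $x$ to $x'$ is a similarity near $x$}. A point $x\neq 0$ which is not good is of one of four types:
\begin{enumerate}[(T1)]
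\item $x\notin B_0\cup\cdots\cup B_q$;
\item $x\in B_0\setminus\{0\}$ and $x$ lies in no $W_j$;
\item $x\in V_{j,k}\setminus V_{j,k+1}$ for some $j,k\geq 1$, and $R_{j,k}(x)$ lies in no $W_i$, $i\geq 0$;
\item $x\in\overline{D_j}$ for some $j\geq 1$.
\end{enumerate}
A point of type (T1) is mapped into $E$. A point of type (T2) reaches a point of type (T1), by Lemma \ref{lem:orbits}(iii). For a point of type (T3), the image $R_{j,k}(x)$ lies outside $B_1\cup W_0$, so it is $0$ or is of type (T1) or (T2).

\begin{lemma}\label{lem:uqr}
The iterates of $f$ have uniformly bounded dilatation, with a bound which does not depend on $\sigma$.
\end{lemma}

\begin{proof}
Let $H_0$ be an almost everywhere bound for the dilatation of $f$, of all the iterates of $f$ on $E$, and of all the maps $R_{j,k}$. It can be chosen independently of $\sigma$. Discard the null set of points whose orbit meets $0$, $\infty$, a point where $f$ has no invertible derivative, or a point where one of these countably many bounds fails. The chain rule holds along all remaining orbits.

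Let $x$ be a remaining point and let $s\geq 1$. Suppose first that $x$ is not good. If $x$ is of type (T1), then $H(x,f^s)\leq H_0^2$. If it is of type (T2), then one application of $f$, followed by applications of $L$, leads to a point of type (T1), so $H(x,f^s)\leq H_0^3$. If it is of type (T3), then Lemma \ref{lem:orbits}(ii) and the two previous cases give $H(x,f^s)\leq H_0^4$. If it is of type (T4), then $x\in V_{j,k}$ for every $k$, and Lemma \ref{lem:orbits}(ii) gives $H(x,f^s)\leq H_0$.

For general $x$, pass repeatedly to the successor for as long as the current point is good and the total number of iterations does not exceed $s$. These steps are similarities near the points concerned, and contribute no dilatation. If any iterations are left, then either they start at a point which is not good, or they form an initial part of a step of kind (G2). Their dilatation is at most $H_0^4$ in the first case, and at most $H_0$ in the second, by Lemma \ref{lem:orbits}(ii). Hence $H(x,f^s)\leq H_0^4$ almost everywhere, for every $s$.
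\end{proof}

So $f$ is uqr. Let $\Omega=\bigcup_{k\geq 0}f^{-k}(E)$ be the basin of $z_0$. It is open and lies in $F(f)$. Orbits outside $\Omega$ stay in $B$, so the iterates are bounded, and hence normal, on the interior of $\Rb\setminus\Omega$. At a point of $\partial\Omega$ they are not equicontinuous, since the orbit of that point stays in $B$ while nearby orbits tend to $z_0\notin\overline B$. Therefore
\begin{equation}\label{eq:julia}
J(f)=\partial\Omega.
\end{equation}

\begin{lemma}\label{lem:components}
The balls $D_j$ are distinct Fatou components outside $\Omega$, and {\rm(R2)} and {\rm(R3)} hold.
\end{lemma}

\begin{proof}
The $D_j$ lie in the disjoint balls $W_j$. By Lemma \ref{lem:orbits}(i) and \eqref{eq:D}, the iterate $f^j$ equals $T_{\sigma(j)}\circ P\circ T_j^{-1}$ on $\overline{D_j}$ and maps it onto $\overline{D_{\sigma(j)}}$. The intermediate images lie in $B_1$, which misses every $D_i$. This gives (R2) and (R3), and shows that $\overline{D_j}$ misses $\Omega$. In particular $D_j\subset F(f)$.

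For $k\geq 1$, the iterate $R_{j,k}$ maps $\partial V_{j,k+1}$ onto $\partial W_{\sigma^k(j)}$, which consists of points of type (T2). So $\partial V_{j,k+1}\subset\Omega$. These spheres converge to $\partial D_j$, and \eqref{eq:julia} gives $\partial D_j\subset J(f)$. Hence $D_j$ is a component of $F(f)$.
\end{proof}

\begin{lemma}\label{lem:all}
Every Fatou component $U$ outside $\Omega$ is a round ball which some iterate of $f$ maps onto one of the $D_j$.
\end{lemma}

\begin{proof}
The balls $B_1,W_0,W_1,W_2,\ldots$ are pairwise disjoint, and their doubles lie in $B$. Their boundaries consist of points of types (T1) and (T2), and so lie in $\Omega$. Every point $x$ which is good or of type (T4) lies in one of these balls; call that ball $\Delta(x)$.

Choose $x_0\in U$ outside the countable backward orbit of $0$, and let $x_{s+1}$ be the successor of $x_s$ for as long as $x_s$ is good. Since $x_0\notin\Omega$, each $x_s$ is good or of type (T4). The step from $x_s$ to $x_{s+1}$ maps a ball which contains $x_s$ and lies in $\Delta(x_s)$ onto $2\Delta(x_{s+1})$ by a similarity. This follows from $S_i(B_i)=B$ in case (G1), and from Lemma \ref{lem:charts}(ii) in case (G2). By induction there are balls $N_s\ni x_0$, with $N_0=\Delta(x_0)$ and $2N_{s+1}\subset N_s$, such that the iterate taking $x_0$ to $x_s$ maps $N_s$ onto $\Delta(x_s)$ by a similarity. In particular $\partial N_s\subset\Omega$.

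If the sequence $(x_s)$ were infinite, the radii of the $N_s$ would tend to $0$, and $x_0$ would lie in $\partial\Omega=J(f)$. So it ends at a point $x_s\in\overline{D_j}$, and $x_s\in D_j$ because $x_s\in F(f)$. The preimage of $D_j$ under the similarity $N_s\to W_j$ is a ball in $F(f)$ which contains $x_0$ and has its boundary in $J(f)$. This ball is $U$.
\end{proof}

Lemma \ref{lem:all} is (R1). Thus $f$ realizes $\sigma$, and both parts of Theorem \ref{thm:realize} are established.

\subsection{Proof of Theorem \ref{thm:main}}

Let $\Lambda$ be the disjoint union of $\N\times\N$ and $\N$. Define $\sigma(i,k)=(i,k+1)$ on the first set, and let $\sigma$ be the identity on the second. Take $f$ from Theorem \ref{thm:realize}(a).

By (R2), the members of the family $\{D_j\}$ which occur in the forward orbit of $D_{(i,1)}$ are exactly $D_{(i,1)},D_{(i,2)},\ldots$, in this order. So this orbit is infinite and $D_{(i,1)}$ is a wandering domain. For different $i$ the orbits are disjoint, since two orbits which meet coincide from then on. If $\sigma(j)=j$, then by (R3) the first return map of $D_j$ is conjugate to $P$ on the unit ball. So the center of $D_j$ lies on a superattracting cycle, and by (R2) different $j$ give different cycles.

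Finally, each component of $f^{-k}(\inte E)$ is mapped onto $\inte E$ by $f^k$, and so contains the only preimage $\infty$ of $\infty$. Hence the basin of $\infty$ is connected. The bounded Fatou components therefore lie outside it, and they are round balls by (R1). \qed

\subsection{Proof of Corollary \ref{cor:manifold}}

Let $\pi:\Rb\to M$ be non-constant and quasiregular. Alexander's construction \cite{Ale}, applied to a smooth triangulation, gives a non-constant quasiregular map $\pi':M\to\Rb$. Choose a point $y$ over which $\pi'\circ\pi$ has no branch point, and let $y_1,\ldots,y_l$ be its preimages. Let $h_3$ be the map of Lemma \ref{lem:power}. Choose a sense-preserving diffeomorphism $\kappa$ of $\Rb$ so that $y_1$ is a simple branch value of $\kappa\circ h_3$ and no branch point of $\kappa\circ h_3$ lies over $y_2,\ldots,y_l$. Then $y$ is a simple branch value of $h=\pi'\circ\pi\circ\kappa\circ h_3$.

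By Theorem \ref{thm:realize}(b) with $\sigma(j)=j+1$, some map $\varphi\circ h\circ\psi$ is uqr and has a wandering domain. The same is then true of its conjugate $g=\psi\circ\varphi\circ h$. Write $g=b\circ a$, where $a=\pi\circ\kappa\circ h_3$ and $b=\psi\circ\varphi\circ\pi'$, and put $f=a\circ b:M\to M$. Then
\[
f^{k+1}=a\circ g^k\circ b,\qquad b\circ f^k=g^k\circ b.
\]
The first identity shows that $f$ is uqr and that $b^{-1}(F(g))\subset F(f)$. Since $b$ is open, the second gives the reverse inclusion. If $U$ is a wandering domain of $g$, then each component of $b^{-1}(U)$ is a Fatou component of $f$ whose forward images lie over the distinct components $g^k(U)$. It is therefore a wandering domain of $f$. \qed

\begin{thebibliography}{99}

\bibitem{Ale} J. W. Alexander, Note on Riemann spaces, \emph{Bull. Amer. Math. Soc.} \textbf{26} (1920), 370--372.

\bibitem{Ber} W. Bergweiler, Iteration of quasiregular mappings, \emph{Comput. Methods Funct. Theory} \textbf{10} (2010), 455--481.

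\bibitem{Bis} C. J. Bishop, Constructing entire functions by quasiconformal folding, \emph{Acta Math.} \textbf{214} (2015), 1--60.

\bibitem{BFN} J. Burkart, A. N. Fletcher, D. A. Nicks, Interpolating quasiregular power mappings, arXiv:2411.10190.

\bibitem{CV} E. Colli, E. Vargas, Non-trivial wandering domains and homoclinic bifurcations, \emph{Ergodic Theory Dynam. Systems} \textbf{21} (2001), 1657--1681.

\bibitem{FM} A. N. Fletcher, G. J. Martin, Cantor's onion: a uniformly quasiregular map whose Julia set is a Cantor set of spheres, arXiv:2611.08773.

\bibitem{FW} A. Fletcher, J.-M. Wu, Julia sets and wild Cantor sets, \emph{Geom. Dedicata} \textbf{174} (2015), 169--176.

\bibitem{Hin} A. Hinkkanen, Uniformly quasiregular semigroups in two dimensions, \emph{Ann. Acad. Sci. Fenn. Math.} \textbf{21} (1996), 205--222.

\bibitem{HMM} A. Hinkkanen, G. J. Martin, V. Mayer, Local dynamics of uniformly quasiregular mappings, \emph{Math. Scand.} \textbf{95} (2004), 80--100.

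\bibitem{IM} T. Iwaniec, G. J. Martin, Quasiregular semigroups, \emph{Ann. Acad. Sci. Fenn. Math.} \textbf{21} (1996), 241--254.

\bibitem{IMbook} T. Iwaniec, G. J. Martin, \emph{Geometric function theory and non-linear analysis}, Oxford University Press, 2001.

\bibitem{KP} M. Kapovich, L. Potyagailo, On the absence of Ahlfors' finiteness theorem for Kleinian groups in dimension three, \emph{Topology Appl.} \textbf{40} (1991), 83--91.

\bibitem{Mar} G. J. Martin, Branch sets of uniformly quasiregular maps, \emph{Conform. Geom. Dyn.} \textbf{1} (1997), 24--27.

\bibitem{MP10} G. J. Martin, K. Peltonen, Sto\"ilow factorization for quasiregular mappings in all dimensions, \emph{Proc. Amer. Math. Soc.} \textbf{138} (2010), 147--151.

\bibitem{MP26} G. J. Martin, K. Peltonen, Examples of uniformly quasiregular mappings with Fatou set having infinitely many components, arXiv:2606.27746.

\bibitem{May} V. Mayer, Uniformly quasiregular mappings of Latt\`es type, \emph{Conform. Geom. Dyn.} \textbf{1} (1997), 104--111.

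\bibitem{Mil} J. Milnor, \emph{Dynamics in one complex variable}, third edition, Princeton University Press, 2006.

\bibitem{Nic} D. A. Nicks, Wandering domains in quasiregular dynamics, \emph{Proc. Amer. Math. Soc.} \textbf{141} (2013), 1385--1392.

\bibitem{NicCantor} D. A. Nicks, Uniformly quasiregular maps of $\R^n$ with Cantor Julia sets, arXiv:2607.22223.

\bibitem{Ric} S. Rickman, \emph{Quasiregular mappings}, Springer-Verlag, 1993.

\bibitem{SulAnn} D. Sullivan, Hyperbolic geometry and homeomorphisms, in \emph{Geometric topology (Athens, Ga., 1977)}, Academic Press, 1979, 543--555.

\bibitem{Sul} D. Sullivan, Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou--Julia problem on wandering domains, \emph{Ann. of Math.} \textbf{122} (1985), 401--418.

\bibitem{TV} P. Tukia, J. V\"ais\"al\"a, Lipschitz and quasiconformal approximation and extension, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} \textbf{6} (1981), 303--342.

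\bibitem{Vai} J. V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Mathematics 229, Springer-Verlag, 1971.

\end{thebibliography}

\end{document}
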